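\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amscd}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\asc}{\operatorname{asc}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\e}{\epsilon}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
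\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\title[Codimension one cohomology of congruence subgroups]
{On the codimension one cohomology of congruence subgroups of $\SL(n,\Z)$
and a conjecture of Ash, Gunnells and McConnell}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be one of the congruence subgroups $\Gamma_0(N)$, $\Gamma_1(N)$,
$\Gamma(N)$ of $\SL_n(\Z)$. Its complex cohomology vanishes above degree
$n(n-1)/2$. We determine the cohomology one degree below this bound, for all
$n$ and $N$, in terms of Dirichlet characters and cusp forms on $\GL(2)$,
$\GL(3)$ and $\GL(4)$. For $n=4$ and prime level, this proves the conjecture of
Ash, Gunnells and McConnell on the Eisenstein part of $H^5(\Gamma_0(p),\C)$.
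In particular, a newform of weight four contributes to that space exactly when
its central $L$-value vanishes.
\end{abstract}

\maketitle

\section*{Introduction}
The cohomology of congruence subgroups is the main source of explicit examples
of automorphic forms on $\GL(n)$. To recognize the cusp forms in it, one has to
know all the other classes. Let $\Gamma_0(N)$ and $\Gamma_1(N)$ be the subgroups
of $\SL_n(\Z)$ consisting of the matrices whose last row is congruent modulo $N$
to $(0,\dots,0,*)$ and to $(0,\dots,0,1)$ respectively. By Borel and Serre
\cite{BS}, their complex cohomology vanishes above the degree
\[
v_n=n(n-1)/2 .
\]
We say that a class of degree $v_n-j$ has {\it codimension} $j$.
For $n=2$, the cohomology is described by the Eichler--Shimura isomorphism.
For $n=3$, there is the following result.

\begin{thm}[\cite{LSch}, \cite{AGG}]
Let $n=3$ and let $p$ be a prime. Then $H^3(\Gamma_0(p),\C)$ is the direct sum
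of the cuspidal cohomology and two copies of the space of elliptic cusp forms
of weight two and level $p$.
\end{thm}

At level one, the two highest degrees are known for every $n$.

\begin{thm}[\cite{LS}, \cite{CP}]\label{thm:levelone}
We have $H^{v_n}(\SL_n(\Z),\C)=0$ for $n\geq 2$, and
$H^{v_n-1}(\SL_n(\Z),\C)=0$ for $n\geq 3$.
\end{thm}

For $n=4$, the highest degree in which cusp forms occur is $5$, which is
codimension one. Ash, Gunnells and McConnell computed $H^5(\Gamma_0(N))$ for
many levels, beginning with \cite{AGM1}. In \cite{AGM3}, they conjectured a
complete list of the Eisenstein classes at prime level
(Conjecture~\ref{conj:AGM}) and checked it for $p\leq 211$. They made no
conjecture for composite level. After their computations with nebentypus
\cite{AGM7}, they asked why some combinations of characters and cusp forms
occur while others do not, and which classes restrict non-trivially to the
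Borel--Serre boundary.

For general $n$, classes of top degree have been studied by Miller, Patzt and
Putman \cite{MPP}, Schwermer \cite{Sch2}, Abdelnaim \cite{Ab} and Scalamandre
\cite{Sca}. In codimension one, there are the stability results of Miller,
Nagpal and Patzt \cite{MNP} for principal congruence subgroups, and the work of
Abdelnaim and Miller \cite{AM} on $\Gamma_0(p)$. Deng \cite{Deng} has extended
Theorem~\ref{thm:levelone} to all codimensions less than $n-1$.

This paper has two main results. The first is a description of the cohomology
of codimension one as a representation of $\GL_n(\A_f)$, for every $n$ and all
levels at once (Theorem~\ref{thm:main}). It is a direct sum of parabolically
induced representations, whose inducing data are taken from two short lists.
The description involves the cohomology of top degree, which we compute along
the way.

The second is a proof of the conjecture of Ash, Gunnells and McConnell
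(Theorem~\ref{thm:AGM}). In numerical terms, it says that for $n=4$
\[
\dim H^5(\Gamma_0(p),\C)=2s_2(p)+s_4^0(p)+2c_3(p)+\dim H^5_{\cusp}(\Gamma_0(p),\C).
\]
Here $s_2(p)$ is the number of newforms of weight two and level $p$, $s_4^0(p)$
is the number of newforms of weight four and level $p$ with vanishing central
$L$-value, and $c_3(p)$ is the dimension of $H^3_{\cusp}(\Gamma_0(p),\C)$ for
$n=3$. We also obtain the corresponding formula for every $n$, level and
nebentypus (Theorem~\ref{thm:series}). Together with Theorem~\ref{thm:main},
this answers the two questions of \cite{AGM7} in degree five. The passage from
representations to dimensions is made by the theory of newforms for $\GL(n)$.

Our proof rests on Franke's description of the space of automorphic forms
\cite{Franke}. It gives a spectral sequence for each cuspidal support, and the
problem is to find the differentials. We first show that a suitable constant
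term map is an isomorphism whenever the support breaks into unrelated upper and
lower parts. This reduces the problem to two kinds of supports.

The first kind is the support of a one-dimensional representation. This summand
of the cohomology was studied by Franke in \cite{Franke2}; in the degrees we
need, we deduce it from Theorem~\ref{thm:levelone}. For the second kind, a count
of degrees leaves a short list of cases. An estimate of degrees for each support
is also the basis of \cite{Deng}. In the remaining cases we compute the
differential. For residual representations, the answer is a special case of a
theorem of Rohlfs and Speh \cite{RS}; see also Mundy \cite{Mundy}. For one
infinite family of supports, the differential is governed by a value of the
$L$-function of an elliptic newform, and this value is central only in weight
four. The influence of central values on Eisenstein cohomology was emphasized
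by Harder \cite{Harder}.

Section~\ref{sec:pre} contains the notation and two computations for induced
representations, one on newforms and one on Lie algebra cohomology.
In section~\ref{sec:eis}, we put Franke's filtration in a combinatorial form and
study constant terms. In section~\ref{sec:conj}, we state the conjecture and the
main theorem, and derive the former from the latter. The two kinds of supports
are treated in section~\ref{sec:supp}, and the main theorem is proved in
section~\ref{sec:pf}.

We work with complex coefficients and say nothing about torsion classes. The
cuspidal cohomology of $\GL(3)$ and $\GL(4)$ enters our formulas as an input.
In particular, we do not discuss the second conjecture of \cite{AGM3}, which
concerns the cuspidal classes lifted from $\mathrm{GSp}(4)$.

\section{Preliminaries}\label{sec:pre}
Subsection~\ref{subsec:not} sets up the cohomology groups to be studied.
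In subsection~\ref{subsec:new}, we count the vectors of level $N$ in an induced
representation. In subsection~\ref{subsec:lie}, we record the relative Lie
algebra cohomology of such a representation.

\subsection{Notations}\label{subsec:not}
Let $\A=\R\times\A_f$ be the ring of adeles of $\Q$. We put $G_n=\GL_n$ and
$\nu=|\det|$. By a {\it module for} $G_n$ we mean a
$(\mathfrak{gl}_n,\OO(n))\times G_n(\A_f)$-module. We write
$V_1\times\dots\times V_r$ for normalized induction from a block upper
triangular parabolic subgroup, both for modules and for smooth representations
of the groups $G_{n_i}(\A_f)$. We also use the associative product
\[
V_1\circ V_2=V_1\nu^{n_2/2}\times V_2\nu^{-n_1/2}.
\]

A Dirichlet character is a character $\chi$ of
$\Q^\times\R_{>0}\backslash\A^\times$. We denote by $\chi_k$ the character
$\chi(\det)$ of $G_k(\A)$, and also its restriction to $G_k(\A_f)$. The
representation $1_{n_1}\circ\dots\circ 1_{n_r}$ is the space of densities on a
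flag variety. In particular, integration gives a surjection
$\chi\circ\chi\to\chi_2$.

Let $\pi=\pi_\infty\otimes\pi_f$ be an irreducible automorphic representation
of $G_n$. Its {\it parity} is the class $\e\in\Z/2$ such that $-1\in G_n(\R)$
acts by $(-1)^\e$. Its {\it weights} are the $n$ coordinates of its
infinitesimal character, normalized so that the weights of $1_n$ form the set
\[
W_n=\{(n-1)/2,\ (n-3)/2,\ \dots,\ (1-n)/2\}.
\]
Let $\cC_n$ be the set of cuspidal representations of $G_n$ with weights $W_n$.
For $k\geq 2$, let $\cS_k$ be the set of cuspidal representations of $G_2$ with
weights $\pm(k-1)/2$. These correspond to the elliptic newforms of weight $k$,
of any level and nebentypus, and they are tempered at every place by Deligne's
theorem. Note that $\cS_2=\cC_2$.

For an open subgroup $K$ of $G_n(\Zh)$, we set
\[
X_K=G_n(\Q)\backslash G_n(\A)/\R_{>0}\SO(n)K .
\]
The group $G_n(\A_f)\times\OO(n)/\SO(n)$ acts on $\varinjlim_K H^q(X_K,\C)$.
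For $\e\in\Z/2$, let $H_j^\e(n)$ be the part of
$\varinjlim_K H^{v_n-j}(X_K,\C)$ on which $\OO(n)$ acts by $\sgn^{n-1+\e}$,
where $\sgn$ is the sign of the determinant. By \cite{BS}, it is zero for $j<0$.
If $\det K=\Zh^\times$ and $\Gamma=K\cap\SL_n(\Z)$, then
\begin{equation}\label{eq:classical}
H^{v_n-j}(\Gamma,\C)=H_j^0(n)^K\oplus H_j^1(n)^K .
\end{equation}
If $K$ is the principal congruence subgroup of level $N$, then the right-hand
side is the sum of $\#(\Z/N)^\times$ copies of $H^{v_n-j}(\Gamma(N),\C)$.

\subsection{Newforms}\label{subsec:new}
Let $K_1(N)$ be the group of elements of $G_n(\Zh)$ whose last row is congruent
to $(0,\dots,0,1)$ modulo $N$. Let $V$ be an admissible representation of
$G_n(\A_f)$ on which the central subgroup $\Zh^\times$ acts by a character
$\eta$. We define the formal Dirichlet series
\[
Z(V)=[\eta]\sum_{N\geq 1}\dim V^{K_1(N)}\,N^{-s},
\]
with coefficients in the group ring of the characters of $\Zh^\times$. We extend
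$Z$ to direct sums by additivity. It is additive in exact sequences.
Put $\zeta=\sum_N N^{-s}$. The theory of newforms and oldforms can be stated as
follows.

\begin{thm}[\cite{JPSS}, \cite{Reeder}]\label{thm:new}
Let $\pi$ be a cuspidal representation of $G_n$ of conductor $N_\pi$, on which
$\Zh^\times$ acts by $\eta_\pi$. Then $Z(\pi_f)=[\eta_\pi]N_\pi^{-s}\zeta^n$.
\end{thm}

\begin{lem}\label{lem:new}
(i) We have $Z(V_1\times V_2)=Z(V_1\circ V_2)=Z(V_1)Z(V_2)$.

(ii) For $k\geq 2$, we have $Z(1_k)=\zeta$, and $Z(\chi_k)=0$ if $\chi\neq 1$.
\end{lem}
\begin{proof}
(i) The cosets of $K_1(N)$ in $G_n(\Zh)$ correspond to the primitive row vectors
$(x_1,x_2)\in(\Z/N)^{n_1}\oplus(\Z/N)^{n_2}$. An element
$\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$ of the parabolic
subgroup sends this vector to $(x_1a,x_1b+x_2d)$. The orbits are therefore
represented by the vectors $(N_2e,e')$ with $N=N_1N_2$, where $e$ and $e'$ are
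the last basis vectors. The stabilizer of such a vector has image
$K_1(N_1)\times K_1(N_2)$ in the Levi factor. Hence
\[
(V_1\times V_2)^{K_1(N)}\simeq\bigoplus_{N_1N_2=N}
V_1^{K_1(N_1)}\otimes V_2^{K_1(N_2)} .
\]
A twist by a power of $\nu$ does not change $Z$.

(ii) This follows from $\det K_1(N)=\Zh^\times$.
\end{proof}

\subsection{Lie algebra cohomology}\label{subsec:lie}
For a module $V$ for $G_n$ and $j\in\Z$, we put
\[
H^q(V)=H^q(\mathfrak{gl}_n,\OO(n);V),\qquad
h_j^\e(V)=H^{v_n-j}(V\otimes\sgn^{n-1+\e}).
\]
These are representations of $G_n(\A_f)$. We omit $\e$ when it is fixed.
Connecting homomorphisms lower the index $j$ by one.

Let $(Y_1,\dots,Y_r)$ be an ordered partition of $W_n$ with $\#Y_i=n_i$.
An {\it inversion} is a pair $(a,b)\in Y_i\times Y_{i'}$ with $i<i'$ and $a<b$.
Let $\inv$ be the number of inversions.

\begin{lem}\label{lem:kostant}
There exist irreducible finite-dimensional representations $E_i$ of
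$G_{n_i}(\R)$ with infinitesimal characters $-Y_i$ which have the following
property. If $V_i$ is a module for $G_{n_i}$ with generalized infinitesimal
character $Y_i$, then
\[
h_j^\e(V_1\times\dots\times V_r)=\bigoplus_{j_1+\dots+j_r+\inv=j}
H^{v_{n_1}-j_1}(V_1\otimes E_1)\times\dots\times H^{v_{n_r}-j_r}(V_r\otimes E_r),
\]
functorially in the $V_i$. Two special cases are as follows.

(i) If $V_i$ has generalized infinitesimal character $W_{n_i}$, then
\[
h_j^\e(V_1\circ V_2)=\bigoplus_{j_1+j_2=j}h^\e_{j_1}(V_1)\circ h^\e_{j_2}(V_2).
\]

(ii) If $n=m+2$, $Y_1=\{\pm(n-1)/2\}$ and $Y_2=W_m$, then $\inv=m$ and the
second factor is $h_{j_2}^{\e+1}(V_2)$.
\end{lem}
\begin{proof}
We argue as in \cite{BW} III.3.3. Let $\mathfrak u$ be the nilpotent radical of
the parabolic subalgebra. Shapiro's lemma and the Hochschild--Serre spectral
sequence reduce us to the cohomology of the Levi subgroup, with the coefficients
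tensored by $H^*(\mathfrak u,\C)$. By Kostant's theorem, exactly one constituent
of $H^*(\mathfrak u,\C)$ has the infinitesimal character needed to contribute.
It lies in degree $\dim\mathfrak u-\inv$. Since
$v_n=\dim\mathfrak u+\sum v_{n_i}$, the K\"unneth formula gives the first
assertion.

In (i), the constituent is the top exterior power of $\mathfrak u^*$. Its
product with the modulus character is $\sgn^{n_2}\boxtimes\sgn^{n_1}$, which
changes $\sgn^{n-1+\e}$ into $\sgn^{n_i-1+\e}$ on the $i$-th factor. In (ii),
the constituent is $\mathrm{Sym}^m(\C^2)^*\boxtimes\det$. The square root of the
modulus character is $|\det|^{-1}$ on $G_m(\R)$, so that
$E_2=\sgn^{n+\e}=\sgn^{m-1+(\e+1)}$.
\end{proof}

\section{Eisenstein series}\label{sec:eis}
In subsection~\ref{subsec:supp}, we decompose the cohomology according to
cuspidal supports and recall the cohomology of the discrete spectrum.
In subsection~\ref{subsec:filt}, we filter each summand by a vanishing condition
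on cuspidal components. In subsection~\ref{subsec:cut}, we use this filtration
to find the kernel and the image of certain constant term maps.

\subsection{Cuspidal supports}\label{subsec:supp}
A {\it support of size} $n$ is a finite set $\Pi$ of cuspidal representations of
general linear groups, not necessarily unitary, whose sets of weights form a
partition of $W_n$. Its elements are pairwise non-isomorphic. We apply the same
terminology to twists of $\Pi$ by real powers of $\nu$. The {\it center} of a
representation is the mean of its weights. By Clozel's purity lemma
(\cite{Clozel} Lemme 4.9), the weights of each $\pi\in\Pi$ are symmetric about
its center, and $\pi_\infty$ is essentially tempered.

Let $\cA(\Pi)$ be the space of automorphic forms on $G_n(\Q)\backslash G_n(\A)$
with cuspidal support $\Pi$. We allow polynomial dependence on $t=\log\nu$, so
that $\cA(\Pi)=\cA(\Pi)^{\R_{>0}}\otimes\C[t]$. The Lie algebra of $\R_{>0}$ acts
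surjectively on $\C[t]$, with kernel $\C$. Hence $H^q(\cA(\Pi))$ is the
$(\mathfrak{sl}_n,\OO(n))$-cohomology of $\cA(\Pi)^{\R_{>0}}$. We put
$H_j^\e(\Pi)=h_j^\e(\cA(\Pi))$.

\begin{thm}[\cite{Franke} Theorem 18, \cite{FS}]\label{thm:borel}
We have $H_j^\e(n)=\bigoplus_\Pi H_j^\e(\Pi)$, where $\Pi$ runs over the
supports with weights $W_n$.
\end{thm}

A {\it segment} in $\Pi$ is a subset $\{\pi,\pi\nu,\dots,\pi\nu^{k-1}\}$.
By \cite{MW1}, it is the cuspidal support of a unique representation $\sigma$ of
$G_{mk}$ in the discrete spectrum modulo twist, where $\pi$ is a representation
of $G_m$. Every discrete representation supported on a subset of $\Pi$ is of
this form. We say that $\sigma$ has {\it type} $(m,k)$. Its weights are
symmetric about its center. We write $\sigma[t]$ for the space of automorphic
forms $\sigma\otimes\C[t]$.

Let $E$ be an irreducible finite-dimensional representation whose infinitesimal
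character is opposite to that of $\sigma$. As above, we have
\[
H^q(\sigma[t]\otimes E)=\sigma_f\otimes
H^q(\mathfrak{sl}_{mk},\OO(mk);\sigma_\infty\otimes E),
\]
and the map
\begin{equation}\label{eq:onto}
H^q(\sigma\otimes E)\longrightarrow H^q(\sigma[t]\otimes E)
\quad\text{is surjective.}
\end{equation}

Write $m=2a+\delta$ with $\delta\in\{0,1\}$. Up to a twist, $\sigma_\infty$ is
the cohomological representation attached to the Levi subgroup
$\GL_k(\C)^a\times\GL_k(\R)^\delta$. By \cite{Speh} and \cite{VZ}, its
cohomology lies in the degrees $R\leq q\leq d_{mk}-R$, where
\[
d_n=\frac{n(n+1)}{2}-1,\qquad R=\frac{mk(mk+1)-2ak^2-\delta k(k+1)}{4}.
\]
So the codimension of a class is at least $e(\sigma)=R-mk+1$. Explicitly,
\begin{equation}\label{eq:e}
e(\sigma)=
\begin{cases}
1-k, & m=1;\\
(k-1)(k-2)/2, & m=2;\\
(k-1)(3k-2)/2, & m=3;\\
1, & (m,k)=(4,1).
\end{cases}
\end{equation}
In all other cases $e(\sigma)\geq 2$. Indeed, $R=mk((m-1)k+1)/4$ for even $m$
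and $R=(m-1)k(mk+1)/4$ for odd $m$, and in these cases $R>mk$.

We need the following exact values from the same references. In each degree
listed, $H^q(\sigma[t]\otimes E)$ is one copy of $\sigma_f$, and in the other
degrees it is zero:
\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
(m,k) & (2,1) & (3,1) & (4,1) & (2,2)\\ \hline
q & 1 & 2,\,3 & 4,\,5 & 3,\,6
\end{array}
\end{equation}
For type $(3,1)$, this assumes that $-1$ acts trivially on
$\sigma_\infty\otimes E$; otherwise the cohomology vanishes. Finally, the group
$h^\e_{1-k}(1_k[t])$ is spanned by the volume form if $\e=0$, and is zero if
$\e=1$. This is because $\OO(k)$ acts on the volume form by $\sgn^{k-1}$.

\subsection{The filtration by links}\label{subsec:filt}
A {\it link} of $\Pi$ is a pair $\{\pi,\pi\nu\}$ contained in $\Pi$. Let $\Delta$
be the set of links. For an ordering $w=(\pi_1,\dots,\pi_l)$ of $\Pi$, let
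$\asc(w)\subset\Delta$ be the set of links in which $\pi$ precedes $\pi\nu$.
Each $\varphi\in\cA(\Pi)$ has a cuspidal component
\[
\varphi_w\in\pi_1[t]\times\dots\times\pi_l[t].
\]
The maps $\varphi\mapsto\varphi_w$ are equivariant, and together they determine
$\varphi$ (\cite{MW2} I.3). A discrete representation has only one non-zero
cuspidal component, the one in which its segment is in increasing order
(\cite{MW1}).

A subset $S\subset\Delta$ partitions $\Pi$ into segments, namely the connected
components of the graph with edges $S$. We call the corresponding discrete
representations $\sigma_1,\dots,\sigma_r$ the {\it blocks} of $S$. We arrange
them by decreasing center, and blocks with the same center by decreasing largest
weight. Put
\[
I_S=\sigma_1[t]\times\dots\times\sigma_r[t].
\]
Let $w_S$ be the ordering of $\Pi$ which lists these segments one after another,
each in increasing order. If $\pi$ and $\pi\nu$ belong to different segments,
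then the segment of $\pi\nu$ has the larger center. Hence $\asc(w_S)=S$.
By taking the cuspidal components of the blocks, we regard $I_S$ as a submodule
of the target of $\varphi\mapsto\varphi_{w_S}$.

For $f\in\sigma_1\times\dots\times\sigma_r$ and $z\in\C^r$, let $f_z$ be the
flat section of $\sigma_1\nu^{z_1}\times\dots\times\sigma_r\nu^{z_r}$ through
$f$, and let $\Eis(f_z)$ be its Eisenstein series. The space $I_S$ is spanned by
the derivatives $(\partial f_z)|_{z=0}$, where $\partial$ has constant
coefficients. Franke's {\it main value} map $\theta_S:I_S\to\cA(\Pi)$ sends this
element to the constant coefficient of the Laurent expansion of
$\partial\,\Eis(f_z)$ along a fixed generic line through $0$. It is linear, but
in general not equivariant. We use the following consequence of Franke's
description of the graded pieces of his filtration.

\begin{thm}[\cite{Franke} Theorem 14]\label{thm:span}
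The subspaces $\theta_S(I_S)$, $S\subset\Delta$, span $\cA(\Pi)$.
\end{thm}

The cuspidal components of $\Eis(f_z)$ are obtained by applying to $f_z$ the
intertwining operators which preserve the order inside each segment. The
identity operator gives the component $w_S$. Since the elements of $\Pi$ are
distinct, different operators give different components at $z=0$. Therefore, for
$x\in I_S$,
\begin{equation}\label{eq:tri}
\theta_S(x)_{w_S}=x,\qquad \theta_S(x)_w=0\ \text{ unless }\ S\subset\asc(w).
\end{equation}

Let $\cU$ be an upward closed family of subsets of $\Delta$. We define a
submodule
\[
\cF_\cU=\{\varphi\in\cA(\Pi)\mid \varphi_w=0\ \text{unless}\ \asc(w)\in\cU\}.
\]

\begin{lem}\label{lem:filt}
Let $\cU'\subset\cU$ be upward closed families such that every element of
$\cU\setminus\cU'$ is minimal in $\cU$. Then the components $\varphi_{w_S}$
induce an isomorphism of modules
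\[
\cF_\cU/\cF_{\cU'}\simeq\bigoplus_{S\in\cU\setminus\cU'}I_S .
\]
\end{lem}
\begin{proof}
By Theorem~\ref{thm:span}, we can write $\varphi=\sum_S\theta_S(x_S)$. If $S$ is
minimal among the sets with $x_S\neq 0$, then $\varphi_{w_S}=x_S$ by
(\ref{eq:tri}). So the expression is unique, and $\varphi$ lies in $\cF_\cU$ if
and only if $x_S=0$ for all $S\notin\cU$. For such $\varphi$ and for $S$ minimal
in $\cU$, we again have $\varphi_{w_S}=x_S$. The lemma follows.
\end{proof}

In particular, $\cA(\Pi)$ has a finite filtration whose graded pieces are the
modules $I_S$, and $I_\Delta$ is a submodule.

\subsection{Cuts}\label{subsec:cut}
For an ordered partition $\Pi=\Pi_1\sqcup\dots\sqcup\Pi_r$, a component of the
constant term gives an equivariant map
\[
c:\cA(\Pi)\longrightarrow\cA(\Pi_1)\times\dots\times\cA(\Pi_r).
\]
If $w_i$ is an ordering of $\Pi_i$, then the component $(w_1,\dots,w_r)$ of
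$c(\varphi)$ is $\varphi_w$, where $w$ is the concatenation of the $w_i$.
We say that the partition is {\it decreasing} if all the weights of $\Pi_i$ are
larger than all those of $\Pi_{i+1}$, for every $i$. A {\it cut} is a decreasing
partition into two non-empty parts.

\begin{prop}\label{prop:cut}
Suppose that the partition is decreasing. Let $\cU$ be the family of subsets of
$\Delta$ which contain a link joining two different parts. Then $c$ is
surjective with kernel $\cF_\cU$.
\end{prop}
\begin{proof}
For a concatenation $w$ as above, $\asc(w)$ is the union of the sets
$\asc(w_i)$, so it does not belong to $\cU$. Thus $c$ vanishes on $\cF_\cU$.
Put $\cU_k=\cU\cup\{S\mid\#S\geq k\}$. By Lemma~\ref{lem:filt}, the submodules
$\cF_{\cU_k}$ filter $\cA(\Pi)/\cF_\cU$, and the $k$-th graded piece is the sum
of the $I_S$ with $S\notin\cU$ and $\#S=k$.

We filter the target by requiring that the components with
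$\sum_i\#\asc(w_i)<k$ vanish. The proof of Lemma~\ref{lem:filt}, applied to the
tensor product of the $\cA(\Pi_i)$, shows that the $k$-th graded piece is the
sum of the modules $I_{S_1}\times\dots\times I_{S_r}$ with $\sum_i\#S_i=k$. The
map $c$ respects the two filtrations. If $S$ is the union of the $S_i$, then
$I_S=I_{S_1}\times\dots\times I_{S_r}$, and $w_S$ is the concatenation of the
$w_{S_i}$. Hence $c$ induces the identity on each graded piece.
\end{proof}

\begin{cor}\label{cor:cut}
Suppose that the partition is decreasing and that no link joins two different
parts. Let $\Pi_i^0$ be the twist of $\Pi_i$ with weights $W_{n_i}$. Then
\[
H_j^\e(\Pi)=\bigoplus_{j_1+\dots+j_r=j,\ j_i\geq 0}
H^\e_{j_1}(\Pi_1^0)\circ\dots\circ H^\e_{j_r}(\Pi_r^0).
\]
\end{cor}
\begin{proof}
The map $c$ is an isomorphism. We apply Lemma~\ref{lem:kostant} (i) and the
vanishing theorem of Borel and Serre.
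\end{proof}

\section{Conjecture on the Eisenstein cohomology}\label{sec:conj}
In \cite{AGM3}, the Eisenstein cohomology is the part of the cohomology which
comes from the Borel--Serre boundary, that is, a Hecke-stable complement to the
kernel of the restriction to the boundary. For an eigenform or an eigenclass
$g$, we denote by $P_g(T)$ its Hecke polynomial at a prime $\ell$ not dividing
the level.

\begin{conj}[\cite{AGM3} Conjecture 1]\label{conj:AGM}
Let $n=4$ and let $p$ be a prime. The Eisenstein part of $H^5(\Gamma_0(p),\C)$
has a basis consisting of the following Hecke eigenclasses.

(i) Two classes for each newform $g$ of weight two on $\Gamma_0(p)$, with Hecke
polynomials $P_g(T)(1-\ell^2T)(1-\ell^3T)$ and $(1-T)(1-\ell T)P_g(\ell^2T)$.

(ii) One class for each newform $g$ of weight four on $\Gamma_0(p)$ whose central
$L$-value vanishes, with Hecke polynomial $(1-\ell T)(1-\ell^2T)P_g(T)$.

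(iii) Two classes for each element $g$ of an eigenbasis of
$H^3_{\cusp}(\Gamma_0(p),\C)$ for $n=3$, with Hecke polynomials
$P_g(T)(1-\ell^3T)$ and $(1-T)P_g(\ell T)$.
\end{conj}

To state the general result, we introduce two lists of representations of the
groups $G_k(\A_f)$. We call $k$ the {\it size}. For a Dirichlet character $\chi$
and $k\geq 1$, let $\St_k(\chi)$ be the subrepresentation of the $k$-fold product
$\chi\circ\dots\circ\chi$ which is the common kernel of the $k-1$ maps induced by
$\chi\circ\chi\to\chi_2$. Automorphic $L$-functions are normalized to have center
$1/2$.

\begin{defn}\label{defn:letters}
Fix $\e\in\Z/2$. The {\it letters of the first kind} are:
\begin{enumerate}
\item[(A1)] $\St_k(\chi)$, where $k\geq 1$ and $\chi$ has parity $\e$;
\item[(A2)] $\pi_f$, where $\pi\in\cS_2$;
\item[(A3)] $\pi_f$, where $\pi\in\cC_3$ has parity $\e$.
\end{enumerate}
The {\it letters of the second kind} are:
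\begin{enumerate}
\item[(B1)] $\chi_2$, where $\chi$ has parity $\e+1$;
\item[(B2)] $\pi_f$, where either $\pi\in\cC_3$ has parity $\e$, or
$\pi\in\cC_4$;
\item[(B3)] $\pi_f\times\chi$, where $\pi\in\cS_3$ and $\chi$ has parity $\e+1$;
\item[(B4)] $\pi_f\times\chi_2$, where $\pi\in\cS_4$, $\chi$ has parity $\e+1$,
and $L(1/2,\pi\otimes\chi^{-1})=0$;
\item[(B5)] $\pi_f\nu^{1/2}\times\pi'_f\nu^{-1/2}$, where $(\pi,\pi')$ is an
ordered pair of distinct elements of $\cS_3$;
\item[(B6)] the kernel of the map from $\pi_f\nu^{1/2}\times\pi_f\nu^{-1/2}$ onto
its unique irreducible quotient, where $\pi\in\cS_3$.
\end{enumerate}
Let $B^\e(k)$ be the direct sum of the letters of the second kind of size $k$.
Let $A^\e(n)$ be the direct sum of the products $b_1\circ\dots\circ b_r$ over all
sequences of letters of the first kind of total size $n$ in which no two
neighbours are of type (A1) with the same $\chi$. We put $A^\e(0)=\C$.
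\end{defn}

The proof of the following theorem occupies sections~\ref{sec:supp}
and~\ref{sec:pf}.

\begin{thm}\label{thm:main}
Let $n\geq 2$ and $\e\in\Z/2$.

(i) As representations of $\GL_n(\A_f)$, we have $H^\e_0(n)\simeq A^\e(n)$ and
\[
H_1^\e(n)\simeq\bigoplus_{a+k+b=n,\ 2\leq k\leq 4}
A^\e(a)\circ B^\e(k)\circ A^\e(b).
\]

(ii) A class of codimension one restricts to zero on the Borel--Serre boundary if
and only if it is cuspidal.
\end{thm}

We first deduce the conjecture.

\begin{thm}\label{thm:AGM}
Conjecture~\ref{conj:AGM} is true for every prime $p$.
\end{thm}
\begin{proof}
By (\ref{eq:classical}), the space $H^5(\Gamma_0(p),\C)$ consists of the vectors
of $H_1^0(4)\oplus H_1^1(4)$ fixed by $\Zh^\times K_1(p)$. There is no elliptic
cusp form of level one and weight at most four. By Theorem~\ref{thm:levelone} and
(\ref{eq:table}), no element of $\cC_3$ or $\cC_4$ has conductor one. An odd
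character is ramified. We now apply Theorem~\ref{thm:new} and
Lemma~\ref{lem:new} to each summand in Theorem~\ref{thm:main} (i), according to
its letter of the second kind.

The letters (B3), (B5) and (B6) are contained in products of two ramified
representations, so they give no vector of level $p$.

For (B1), we must have $\chi=1$, and hence $\e=1$. The remaining letters have
total size two. They cannot be of type (A1), since this would involve a product
of two odd characters. What remains is $\pi_f\circ 1_2$ and $1_2\circ\pi_f$,
where $\pi\in\cS_2$ has conductor $p$ and trivial central character.

For (B4), we again have $\chi=1$ and $\e=1$. We obtain $\pi_f\times 1_2$, where
$\pi\in\cS_4$ has conductor $p$, trivial central character and $L(1/2,\pi)=0$.

For (B2) with $\pi\in\cC_3$, the remaining letter must be unramified. So it is
the trivial character and $\e=0$. We obtain $\pi_f\circ 1$ and $1\circ\pi_f$,
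where $\pi$ has conductor $p$ and trivial central character. These $\pi$ index an
eigenbasis of $H^3_{\cusp}(\Gamma_0(p),\C)$.

Each of these summands has a one-dimensional space of $K_1(p)$-fixed vectors.
The reciprocal roots of the Hecke polynomial are $\ell^{3/2}$ times the Satake
parameters, which gives the polynomials in the conjecture. The only other
summands are the letters (B2) with $\pi\in\cC_4$. They make up the cuspidal
cohomology, which is the kernel of the restriction to the boundary by
Theorem~\ref{thm:main} (ii).
\end{proof}

Next we treat arbitrary $n$, level and nebentypus. To a set of cuspidal
representations we attach the series $\sum_\pi[\eta_\pi]N_\pi^{-s}$. Let $X_\e$,
$S_k$, $C_3^\e$ and $C_4$ be the series attached to the Dirichlet characters of
parity $\e$, to $\cS_k$, to the elements of $\cC_3$ of parity $\e$, and to
$\cC_4$ respectively. Let $S_4^0$ be the series attached to the $\pi\in\cS_4$
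with $L(1/2,\pi)=0$. Put
\[
\beta_n=Z(H_1^0(n))+Z(H_1^1(n)).
\]
The coefficient of $[\eta]N^{-s}$ in $\beta_n$ is the dimension of the part of
$H^{v_n-1}(\Gamma_1(N),\C)$ on which the diamond operators act by $\eta$. For
$\eta=1$, it is the Betti number of $\Gamma_0(N)$.

\begin{thm}\label{thm:series}
We have $\sum_{n\geq 2}\beta_nx^n=a_0^2b_0+a_1^2b_1$, where $y=\zeta x$ and
\begin{align*}
a_0^{-1}&=1-X_0y-S_2y^2-C_3^0y^3+\frac{xy}{1+x},\\
a_1^{-1}&=1-X_1y-S_2y^2-C_3^1y^3,\\
b_0&=(C_3^0+S_3X_1)y^3+(C_4+S_3^2)y^4,\\
b_1&=(C_3^1+S_3X_0)y^3+(C_4+S_3^2)y^4+xy+S_4^0xy^3 .
\end{align*}
In particular,
\[
\beta_4=(3X_1^2+2S_2+S_4^0)\zeta^3
+2(C_3^0X_0+C_3^1X_1+2S_3X_0X_1+S_3^2+C_4)\zeta^4 .
\]
\end{thm}
\begin{proof}
The irreducible quotient in (B6) has no $K_1(N)$-fixed vector. Indeed, $\pi$ has
conductor exponent $c>0$ at some prime $\ell$. The local component of the
quotient at $\ell$ is a Speh representation, whose newform has level $(0,0,c,c)$
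in the sense of \cite{AKY}. By the main theorem of that paper, there is no fixed
vector at the lexicographically smaller levels $(0,0,0,i)$, which correspond to
the groups $K_1(\ell^i)$. So Theorem~\ref{thm:new} and Lemma~\ref{lem:new} give
$\sum_kZ(B^\e(k))x^k=b_\e$.

Put $u_\chi=\sum_{k\geq1}Z(\St_k(\chi))x^k$. The usual count of words without
equal neighbours gives
\[
\sum_nZ(A^\e(n))x^n=
\Bigl(1-\sum_{\chi}\frac{u_\chi}{1+u_\chi}-S_2y^2-C_3^\e y^3\Bigr)^{-1},
\]
where $\chi$ runs over the characters of parity $\e$. By (\ref{eq:St}) below, we
have $u_\chi/(1+u_\chi)=\sum_{k\geq1}(-1)^{k-1}Z(\chi_k)x^k$. This is $Z(\chi)x$
for $\chi\neq1$, and $y/(1+x)$ for $\chi=1$. So the displayed series is $a_\e$,
and the assertion follows from Theorem~\ref{thm:main} (i).
\end{proof}

\section{Cohomology of cuspidal supports}\label{sec:supp}
We compute $H_0(\Pi)$ and $H_1(\Pi)$ for two kinds of supports. The {\it string}
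$\Pi(\chi,k)$ is the cuspidal support of $\chi_k$. A support of size at least two
is {\it connected} if it has no cut. Strings are treated in
subsection~\ref{subsec:string}. In subsection~\ref{subsec:conn}, we list the
connected supports which can contribute. Subsections~\ref{subsec:speh}
and~\ref{subsec:central} deal with the two families in that list for which a
differential has to be computed.

\subsection{Strings}\label{subsec:string}
Let $\Pi=\Pi(1,k)$. A subset $S\subset\Delta$ corresponds to a composition
$(k_1,\dots,k_r)$ of $k$. We consider the representation
$V_S=1_{k_1}\circ\dots\circ 1_{k_r}$ of $G_k(\A_f)$, which is a quotient of
$V_\emptyset$.

At each prime $\ell$, the local factor of $V_\emptyset$ is multiplicity free.
Its constituents $\tau_{\ell,T}$ are indexed by the subsets $T\subset\Delta$, in
such a way that $\tau_{\ell,T}$ occurs in the local factor of $V_S$ exactly when
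$S\subset T$ (\cite{BW} X.4). The only spherical constituent is the trivial
representation $\tau_{\ell,\Delta}$. So $V_\emptyset$ is multiplicity free, with
constituents $\tau=\bigotimes_\ell\tau_{\ell,T_\ell}$, where $T_\ell=\Delta$ for
almost all $\ell$. Put $T(\tau)=\bigcap_\ell T_\ell$. Then
\begin{equation}\label{eq:occurs}
\tau\ \text{occurs in}\ V_S\iff S\subset T(\tau).
\end{equation}
These representations have infinite length, but they are admissible.
Multiplicities are thus well defined and can be computed at a fixed level.

By (\ref{eq:occurs}), the constituents of $\St_k(1)$ are exactly the $\tau$ with
$T(\tau)=\emptyset$. Inclusion and exclusion gives
\begin{equation}\label{eq:St}
Z(\St_k(\chi))=\sum_{k_1+\dots+k_r=k}(-1)^{k-r}Z(\chi_{k_1})\cdots Z(\chi_{k_r}).
\end{equation}

\begin{prop}\label{prop:string}
Let $\Pi=\Pi(\chi,k)$.

(i) If $\chi$ has parity $\e$, then $H_0^\e(\Pi)=\St_k(\chi)$ and
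$H_1^\e(\Pi)=0$.

(ii) If $\chi$ has parity $\e+1$, then $H_0^\e(\Pi)=0$. The space $H_1^\e(\Pi)$
is $\chi_2$ for $k=2$, and is zero otherwise.
\end{prop}
\begin{proof}
Twisting by $\chi^{-1}$ adds the parity of $\chi$ to $\e$, so we may assume that
$\chi=1$. By Lemma~\ref{lem:kostant}, each $h_j(I_S)$ is a finite sum of copies
of $V_S$. Hence every constituent of $H_j(\Pi)$ is a constituent of
$V_\emptyset$.

Let $\tau$ be a constituent of $V_\emptyset$. Put $T=T(\tau)$, and let
$(k_1,\dots,k_r)$ be the corresponding composition. We apply
Proposition~\ref{prop:cut} to the partition of $\Pi$ defined by $T$. The kernel
of $c$ is filtered by the $I_S$ with $S\not\subset T$. By (\ref{eq:occurs}),
$\tau$ does not occur in its cohomology in any degree. So the multiplicity of
$\tau$ in $H_j(\Pi)$ equals its multiplicity in
\[
\bigoplus_{j_1+\dots+j_r=j,\ j_i\geq 0}
H_{j_1}(\Pi(1,k_1))\circ\dots\circ H_{j_r}(\Pi(1,k_r)).
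\]
Now $\tau$ occurs once in $V_\emptyset$, and it occurs in $V_T$. Therefore it
occurs in a product $\tau_1\circ\dots\circ\tau_r$ of constituents only when all
the $\tau_i$ are trivial, and then it occurs once. The trivial representation is
the only constituent with a vector of level one. It follows that the multiplicity
of $\tau$ in $H_j(\Pi)$ is
\[
\sum_{j_1+\dots+j_r=j,\ j_i\geq0}\ \prod_{i=1}^r
\dim H_{j_i}^\e(\Pi(1,k_i))^{G_{k_i}(\Zh)} .
\]
Suppose that $j\leq 1$. By Theorem~\ref{thm:levelone} and (\ref{eq:classical}), a
factor in this sum is non-zero only for the constant functions in degree zero,
that is, for $(k_i,j_i,\e)=(1,0,0)$ or $(2,1,1)$. In these two cases it is $1$.

This proves (ii), and the vanishing of $H_1$ in (i). It also shows that for
$\e=0$ the constituents of $H_0(\Pi)$ are the $\tau$ with $T(\tau)=\emptyset$,
each with multiplicity one. For $T=\emptyset$, the map $c$ induces
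$H_0(\Pi)\to V_\emptyset$. Its kernel contains no such $\tau$, and hence is zero.
Its image has the same constituents as $\St_k(1)$. Since $V_\emptyset$ is
multiplicity free, the image is $\St_k(1)$.
\end{proof}

\subsection{Connected supports}\label{subsec:conn}
Let $S\subset\Delta$ have blocks $\sigma_1,\dots,\sigma_r$. Let $\inv(S)$ be the
number of inversions of the partition of $W_n$ formed by their weights. By
Lemma~\ref{lem:kostant}, we have
\begin{equation}\label{eq:jS}
h_j(I_S)=0\quad\text{for}\quad j<j(S):=\inv(S)+\sum_ie(\sigma_i).
\end{equation}

\begin{lem}\label{lem:list}
Suppose that $\Pi$ is connected. Then $j(S)\geq 0$, and $j(S)\leq 1$ only in the
following cases.

(i) There is one block. Its type is $(2,1)$, $(3,1)$ or $(2,2)$, with $j(S)=0$,
or $(4,1)$ or $(2,3)$, with $j(S)=1$.

(ii) The blocks are $\pi\nu^{1/2}$ and $\pi'\nu^{-1/2}$ with
$\pi,\pi'\in\cS_3$, and $j(S)=1$.

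(iii) The blocks are $\pi\in\cS_n$ and $\chi_{n-2}$ with $n\geq 3$, and $j(S)=1$.
\end{lem}
\begin{proof}
Let $\xi$ be a block which is a character of $G_k$. Its weights form an interval
in $W_n$. Since $\Pi$ is connected, the largest element of $W_n$ does not belong
to a character. The position just above the interval is not a cut. So some
element of $\Pi$, which is necessarily not a character, has weights on both sides
of the interval. The block containing this element forms at least $k$ inversions
with $\xi$, in whichever order the two blocks occur.

By (\ref{eq:e}), we have $e(\xi)=1-k$, while $e(\sigma)\geq0$ for the blocks
which are not characters. Thus $j(S)\geq u$, where $u$ is the number of blocks
which are characters. Suppose now that $j(S)\leq 1$.

If $u=0$ and $r=1$, then (\ref{eq:e}) gives (i).

Let $u=0$ and $r\geq 2$. Since there is no cut, we have $\inv(S)=1$. List the
weights block by block, decreasingly in each block. This list differs from the
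decreasing one by a single transposition of neighbours, which takes place at the
boundary between two blocks. Any other boundary would be a cut, so $r=2$. The
gaps between the weights of the first block are $1,\dots,1,2$, and those of the
second are $2,1,\dots,1$. Both blocks have size at least two and symmetric
weights. Hence both have size two, and we get (ii).

Let $u=1$, let $\xi$ be the character of $G_k$ among the blocks, and let $\sigma$
be a block with weights on both sides of $\xi$. There are exactly $k$ inversions,
all of them between $\xi$ and $\sigma$. So for any two blocks other than $\xi$,
the weights of one lie above those of the other. A third block would then produce
a cut. Thus the weights of $\sigma$ are the complement of those of $\xi$. By
symmetry, $\sigma$ has the same number $a$ of weights on each side. The number of
inversions is $ak$, so that $a=1$. This is (iii).
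\end{proof}

\subsection{Speh representations}\label{subsec:speh}
The next lemma is a special case of the results of Rohlfs and Speh \cite{RS}. We
include a short proof.

\begin{lem}\label{lem:speh}
Let $\sigma$ be a discrete representation of type $(2,k)$ with weights $W_{n}$,
where $n=2k$ and $k\geq 2$. Put $R=k(k+1)/2$. Then the classes of $\sigma$ of
degree $d_n-R$ vanish in the cohomology of $X_K$.
\end{lem}
\begin{proof}
We may assume that $K$ is neat. Let $\omega$ be a harmonic form of degree $d_n-R$
with coefficients in $\sigma^K$. Suppose that its class is not zero. By
Poincar\'e duality, there is a closed $R$-form $\alpha$ with compact support such
that $\int\alpha\wedge\omega\neq0$.

By \cite{BG}, the square integrable harmonic forms on $X_K$ have coefficients in
finitely many discrete representations. By \cite{JS2}, there is an unramified
Hecke operator which acts as $1$ on the contragredient $\widetilde\sigma$ and as
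$0$ on the others. Its transpose acts as $1$ on $\sigma$. After applying this
operator to $\alpha$, we may assume that the harmonic projection $\alpha_0$ of
$\alpha$ has coefficients in $\widetilde\sigma$. Since $\omega$ is harmonic and
square integrable, $\alpha_0$ is not zero. By the Kodaira decomposition,
$\alpha-\alpha_0$ is a limit of exact forms, and hence is exact. So the class of
$\alpha_0$ restricts to zero on every face of the boundary.

The restriction to a face is computed by the constant term, and the cuspidal
cohomology of a Levi subgroup injects into its cohomology (see \cite{Sch1}). The
constant term of type $(2,\dots,2)$ embeds $\widetilde\sigma$ in
\[
V=\pi\nu^{(1-k)/2}[t]\times\dots\times\pi\nu^{(k-1)/2}[t],
\]
where $\pi\in\cS_{k+1}$ because the weights are $W_{2k}$. Thus $\alpha_0$ gives a
non-zero coboundary in the $(\mathfrak{gl}_n,\SO(n))$-complex of $V$.

By Frobenius reciprocity, each $\SO(n)$-type of $V$ contains a character
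$(a_1,\dots,a_k)$ of $\SO(2)^k$ with $|a_i|\geq k+1$ for all $i$. For this
character, $\sum|a_i|\geq 2R$. On the other hand, the characters of $\SO(2)^k$ on
the space $\mathfrak p$ of symmetric matrices satisfy $\sum|a_i|\leq2$. Hence
$\mathrm{Hom}_{\SO(n)}(\bigwedge^{R-1}\mathfrak p,V)=0$, and there is no non-zero
coboundary of degree $R$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:speh}
(i) Let $\Pi=\{\pi\nu^{1/2},\pi'\nu^{-1/2}\}$ with $\pi,\pi'\in\cS_3$. Then
$H_0(\Pi)=0$. The space $H_1(\Pi)$ is the letter (B5) if $\pi\neq\pi'$, and the
letter (B6) if $\pi=\pi'$.

(ii) If $\Pi$ is the support of a representation of type $(2,3)$, then
$H_0(\Pi)=H_1(\Pi)=0$.
\end{prop}
\begin{proof}
(i) By Lemma~\ref{lem:kostant} and (\ref{eq:table}), the space $h_j(I_\emptyset)$
is $\pi_f\nu^{1/2}\times\pi'_f\nu^{-1/2}$ for $j=1$, and is zero otherwise. If
$\pi\neq\pi'$, there is no link and $\cA(\Pi)\simeq I_\emptyset$.

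If $\pi=\pi'$, then $I_\Delta=\sigma[t]$ with $\sigma$ of type $(2,2)$. By
(\ref{eq:table}), we have an exact sequence
\[
0\to H_1(\Pi)\to\pi_f\nu^{1/2}\times\pi_f\nu^{-1/2}\to\sigma_f\to H_0(\Pi)\to0 .
\]
The map $\sigma_f\to H_0(\Pi)$ is zero by Lemma~\ref{lem:speh}. At each prime,
the induced representation is a standard module, so that $\sigma_f$ is its unique
irreducible quotient. This proves (i).

(ii) By Lemma~\ref{lem:list}, we have $j(\Delta)=1$, and $j(S)\geq2$ for
$S\neq\Delta$. So $H_0(\Pi)=0$, and $H_1(\Pi)$ is the image of $h_1(I_\Delta)$.
The degree in question is $14=d_6-6$, so the image is zero by
Lemma~\ref{lem:speh}.
\end{proof}

\subsection{Central $L$-values}\label{subsec:central}
It remains to treat case (iii) of Lemma~\ref{lem:list}. We begin with the
intertwining operator
\[
M(z):\nu^z\times\pi\longrightarrow\pi\times\nu^z
\]
on $G_3$.

\begin{lem}\label{lem:M}
Let $\pi\in\cS_{m+2}$ with $m\geq2$, and put $z_0=(m-1)/2$. Then $M(z)$ is
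holomorphic at $z_0$. It vanishes there if and only if $m=2$ and $L(1/2,\pi)=0$.
Otherwise $M(z_0)=M_\infty\otimes M_f$, where $M_\infty$ is an isomorphism and
$M_f\neq0$.
\end{lem}
\begin{proof}
Let $\Sigma$ be a finite set of places containing $\infty$ and the ramified
primes. On the vectors which are spherical outside $\Sigma$, the operator $M(z)$
is the product of the local operators at the places in $\Sigma$ and the scalar
\[
L^\Sigma(z,\widetilde\pi)/L^\Sigma(z+1,\widetilde\pi).
\]
Since $\pi$ is tempered, the local operators converge and are non-zero for
$\mathrm{Re}(z)>0$, and the local $L$-factors have no poles there. So $M(z)$ is
holomorphic at $z_0$, and it vanishes exactly when $L(z_0,\widetilde\pi)=0$. This
is impossible for $z_0\geq1$ by \cite{JS1}. For $z_0=1/2$, it is equivalent to
$L(1/2,\pi)=0$ by the functional equation.

The number $z_0$ lies strictly between the weights $\pm(m+1)/2$ of $\pi$. By the
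reducibility criterion of Speh and Vogan \cite{SV}, the two induced
representations of $\GL_3(\R)$ are then irreducible. Hence the non-zero operator
$M_\infty$ is an isomorphism.
\end{proof}

\begin{prop}\label{prop:central}
Let $\Pi=\{\pi\}\cup\Pi(\chi,m)$, where $m\geq1$ and $\pi\in\cS_{m+2}$. Then
$H_0^\e(\Pi)=0$. We have $H_1^\e(\Pi)=\pi_f\times\chi_m$ if $\chi$ has parity
$\e+1$ and one of the following conditions holds:

(i) $m=1$;

(ii) $m=2$ and $L(1/2,\pi\otimes\chi^{-1})=0$.

\noindent
In all other cases, $H_1^\e(\Pi)=0$.
\end{prop}
\begin{proof}
After a twist, we may assume that $\chi=1$. We have $I_\Delta=\pi[t]\times1_m[t]$.
By Lemma~\ref{lem:list}, we have $j(\Delta)=1$, and $j(S)\geq2$ for
$S\neq\Delta$. So $H_0(\Pi)=0$, and $H_1(\Pi)$ is a quotient of $h_1(I_\Delta)$.
Lemma~\ref{lem:kostant} (ii) gives
\[
h_1^\e(I_\Delta)=\pi_f\times h^{\e+1}_{1-m}(1_m[t]).
\]
This is zero for $\e=0$. From now on let $\e=1$. Then $h_1(I_\Delta)$ is
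$J=\pi_f\times 1_m$, which is irreducible by \cite{Bernstein}. If $m=1$, there is
no link and the proof is complete.

Let $m\geq2$. Let $S$ be obtained from $\Delta$ by deleting the link which
contains the character $\mu=\nu^{(m-1)/2}$ of $G_1$. Put $\xi=1_{m-1}\nu^{-1/2}$.
The family $\{S,\Delta\}$ defines submodules $\cF\subset\cA(\Pi)$ and
$\cF'\subset\cA(\Pi(1,m))$. The constant term map
$c:\cA(\Pi)\to\pi[t]\times\cA(\Pi(1,m))$ sends $\cF$ into $\pi[t]\times\cF'$. By
Lemma~\ref{lem:filt}, we get a commutative diagram with short exact rows
\[
\begin{CD}
I_\Delta @>>> \cF @>>> \mu[t]\times\pi[t]\times\xi[t]\\
@| @VV{c}V @VVV\\
I_\Delta @>>> \pi[t]\times\cF' @>>> \pi[t]\times\mu[t]\times\xi[t].
\end{CD}
\]
The module at the top right is $I_S$. By the formula for the constant terms of
Eisenstein series, the right vertical map is induced by $M(z_0)$ on the submodule
$\mu\times\pi\times\xi$. Let $\delta:h_2(I_S)\to J$ and $\delta'$ be the
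connecting maps of the upper and the lower row.

{\it Step 1: the map $\delta'$.}
By Lemma~\ref{lem:kostant} (ii), the map $\delta'$ is obtained by induction from
the identity of $\pi_f$ and the connecting map of $\cF'$,
\[
\delta'':\ h^0_{2-m}(\mu[t]\times\xi[t])=1\circ 1_{m-1}\ \longrightarrow\
h^0_{1-m}(1_m[t])=1_m .
\]
We claim that $\delta''\neq0$. Consider the spherical Eisenstein series on $G_m$
induced from $\mu\nu^{(m-1)z}\times\xi\nu^{-z}$, which is essentially Epstein's
zeta function. It has a simple pole at $z=0$ with constant residue. The
coefficient $\varphi_0$ of $z^0$ in its Laurent expansion lies in $\cF'$. Its
Laplace eigenvalue has a simple zero at $z=0$, so the Laplacian of $\varphi_0$ is
a non-zero constant. Thus the volume form is a multiple of $d(*d\varphi_0)$, and
$*d\varphi_0$ is a cochain with values in $\cF'$. This proves the claim.

It follows that $\delta''$ is a non-zero multiple of the integration of densities
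over $\mathbf{P}^{m-1}(\A_f)$.

{\it Step 2: the case $M(z_0)\neq0$.}
Let $Q=\bigotimes_\ell Q_\ell\subset\pi_f\times\mu$ be the image of $M_f$. By
Lemma~\ref{lem:M} and (\ref{eq:onto}), the image of $h_2(\mu\times\pi\times\xi)$
in
\[
h_2(\pi[t]\times\mu[t]\times\xi[t])=\pi_f\times\mu\times\xi
\]
is $Q\times\xi$. We show that $\delta'$ is not zero on $Q\times\xi$. It is a
tensor product of local maps, which are non-zero on the spherical vectors of
$Q_\ell\times\xi$ for almost all $\ell$. So it suffices to treat one prime $\ell$
at a time.

Choose $q\in Q_\ell$ whose value $q(1)\in\pi_\ell$ at the identity is not zero.
Let $P$ be the parabolic subgroup of $G_n(\Q_\ell)$ of type $(3,m-1)$, and let
$U_0$ be a compact open subgroup of the opposite unipotent radical. Take the
element of $Q_\ell\times\xi$ which is supported on $PU_0$ and equal to $q$ on
$U_0$. Regard it as a function with values in $\pi_\ell$, and restrict it to the
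lower right block $G'=G_m(\Q_\ell)$. The restriction is supported on
$(P\cap G')(U_0\cap G')$, and it equals $q(1)$ on $U_0\cap G'$. Its integral over
$\mathbf{P}^{m-1}(\Q_\ell)$ is therefore a positive multiple of $q(1)$.

Hence $\delta\neq0$. Since $J$ is irreducible, $\delta$ is surjective. So $J$
maps to zero in $h_1(\cF)$, and $H_1(\Pi)=0$.

{\it Step 3: the case $M(z_0)=0$.}
By Lemma~\ref{lem:M}, we have $m=2$ and $L(1/2,\pi)=0$. In this case
$\cF=\cA(\Pi)$. Consider the Eisenstein series induced from
$\nu^{1/2+z}\times\pi\times\nu^{-1/2-z}$. Each of its cuspidal components is given
by a product of operators of rank one, with one factor for each pair whose order
is reversed. The operator which exchanges the two characters has a simple pole at
$z=0$. The two operators which exchange $\pi$ with a character vanish at $z=0$,
by Lemma~\ref{lem:M} and the same argument with $\pi$ in place of
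$\widetilde\pi$.

A permutation which reverses the two characters also reverses $\pi$ and one of
them. So all the cuspidal components are holomorphic at $z=0$, and hence so is the
Eisenstein series (\cite{MW2} I.4.10). Its value at $z=0$ is an equivariant map
$\mu\times\pi\times\xi\to\cF$ which lifts the inclusion of
$\mu\times\pi\times\xi$ in $I_S$. This inclusion is surjective on $h_2$, by
(\ref{eq:onto}) and Lemma~\ref{lem:kostant}. Therefore $\delta=0$ and
$H_1(\Pi)=J$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:pf}
(i) Let $\Pi$ be a support with weights $W_n$. If a link $\{\pi,\pi\nu\}$ crosses
a cut, then all the weights of $\pi\nu$ are larger than those of $\pi$. This
forces $\pi$ to be a character. We divide $\Pi$ at all the cuts which are not
crossed by a link, and obtain a decreasing partition
$\Pi_1\sqcup\dots\sqcup\Pi_r$.

Suppose that some $\Pi_i$ still has a cut. Then the two weights next to this cut
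belong to linked characters. On the other side of each of these characters, there
is either the end of $\Pi_i$ or another cut. By induction, $\Pi_i$ is a twist of a
string. Thus each $\Pi_i^0$ is a string or is connected. Conversely, a sequence of
strings and connected supports of total size $n$ comes from a support $\Pi$ if and
only if no two neighbours are strings with the same character, and $\Pi$ is then
unique.

By Corollary~\ref{cor:cut}, we have
\begin{align*}
H_0(\Pi)&=H_0(\Pi_1^0)\circ\dots\circ H_0(\Pi_r^0),\\
H_1(\Pi)&=\bigoplus_{i=1}^r
H_0(\Pi_1^0)\circ\dots\circ H_1(\Pi_i^0)\circ\dots\circ H_0(\Pi_r^0).
\end{align*}
By Proposition~\ref{prop:string}, the strings contribute the letters (A1) to $H_0$
and (B1) to $H_1$. By (\ref{eq:jS}), a connected support can contribute only if it
appears in Lemma~\ref{lem:list}. Those consisting of one cuspidal representation
contribute (A2) and (A3) to $H_0$ and (B2) to $H_1$, by (\ref{eq:table}). The
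others contribute nothing to $H_0$, and contribute (B3)--(B6) to $H_1$, by
Propositions~\ref{prop:speh} and~\ref{prop:central}.

The characters in (A1) and in (B1) have different parities. So the condition on
neighbours imposes nothing next to a letter of the second kind. Summing over $\Pi$
by Theorem~\ref{thm:borel}, we obtain (i).

(ii) It is well known that cuspidal classes restrict to zero on the boundary.
Conversely, a class which restricts to zero is represented by a form with compact
support. As in the proof of Lemma~\ref{lem:speh}, it is also represented by a
square integrable harmonic form. So it lies in the sum of the images of the spaces
$h_1(\sigma[t])$, where $\sigma$ runs over the discrete representations with
weights $W_n$.

For $n=2$, the degree is zero and the restriction is injective. Let $n\geq3$. If
$\sigma$ is a character, then the image is zero by Proposition~\ref{prop:string}.
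If $\sigma$ is neither a character nor cuspidal, then (\ref{eq:e}) and
(\ref{eq:table}) show that $h_1(\sigma[t])$ can be non-zero only for type $(2,3)$.
In that case the image is zero by Proposition~\ref{prop:speh} (ii). Hence the class
is cuspidal, and Theorem~\ref{thm:main} is proved. \qed

\begin{rem}
For $n=4$, the classes given by (B4) are ghost classes: they are non-zero on the
boundary, but vanish on each of its faces. Indeed, their restrictions to the
maximal faces factor through the spaces $h_1(\cA(\Pi_1)\times\cA(\Pi_2))$, where
$\Pi_1\sqcup\Pi_2=\{\chi\nu^{1/2},\pi,\chi\nu^{-1/2}\}$. If the two characters lie
in the same part, this space is zero by Lemma~\ref{lem:kostant} (ii) and \cite{BS}.
Otherwise neither part contains a link. Each character then forms an inversion with
$\pi$, and the space is again zero by Lemma~\ref{lem:kostant}.
\end{rem}

\end{document}
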